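# Suppression of vortex shedding past a cylinder via fast rotation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Navier–Stokes equations outside a disk which spins with angular velocity $\Omega$ in a uniform stream of speed $U$, under the no-slip condition. Steady flow past an obstacle is known to be stable when $U$ is small, while at moderate $U$ it is observed to give way to periodic vortex shedding. We prove that fast rotation restores stability at every Reynolds number: for each $U>0$ and all sufficiently large $|\Omega|$, there is a steady flow which is linearly and nonlinearly asymptotically stable in $L^2$. The rotation surrounds the disk with a large eddy, in which enhanced dissipation leaves only the average of the vorticity along streamlines. This average interacts too weakly with the wake to sustain an instability.

## 1 Introduction

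Consider a viscous incompressible fluid in $D=\{x\in\mathbb R^2: r=|x|>1\}$, streaming past a rotating disk:

$$
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \operatorname{div}u=0,\\
u|_{r=1}=\Omega e_\theta,\qquad u\to Ue_1\ \text{ as } r\to\infty .
\end{cases}\tag{1.1}
$$

The radius and the viscosity are normalized to one, so the Reynolds number based on the diameter is $2U$. By reflection we may take $\Omega\ge0$.

For $\Omega=0$, computations show that the steady flow loses stability near Reynolds number $46$, and the von Kármán street appears [9]. Rotation has been studied as a way of controlling this wake since Prandtl [19]. Numerically, shedding stops at $\Omega/U\approx2$, returns in a narrow window at higher rotation rates, and then stops again [10, 16, 21]. Glauert [7] and Moore [17] described the rapidly rotating regime formally, as a potential flow with circulation corrected by a thin periodic boundary layer.

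The rigorous theory with $U\neq0$ concerns small Reynolds numbers. In that regime Finn and Smith [4] constructed steady flows; see [5, 12] for the existence problem, which goes back to Leray. Maekawa [15] proved that these flows are stable under perturbations which are small in a weighted $L^\infty$ norm. Watanabe [22] recently proved $L^2$ stability of small forced flows near a uniform stream in the whole plane.

For $U=0$ there is the explicit solution $\Omega e_\theta/r$. Its stability was proved for small $\Omega$ in [14]. For large $\Omega$ it was proved in [13], with no-slip replaced by a boundary condition on the vorticity. Steady perturbations of this flow at large $\Omega$ were studied in [6, 18]. To our knowledge, no steady solution of (1.1) has been shown to be stable, even spectrally, outside the regime of small $U$.

We show that fast rotation gives a stable flow for every $U$. If $u_s$ is a steady solution, the perturbation $v=u-u_s$ satisfies

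$$
\begin{cases}
\partial_tv-\Delta v+u_s\cdot\nabla v+v\cdot\nabla u_s+\kappa\,v\cdot\nabla v+\nabla p=0,\\
\operatorname{div}v=0,\qquad v|_{r=1}=0,\qquad v(0)=v_{in},
\end{cases}\tag{1.2}
$$

with $\kappa=1$. The case $\kappa=0$ is the linearized problem. Let $\mathbf H$ be the closure in $L^2(D)$ of the divergence-free test fields.

**Theorem 1.** *There is an absolute constant $K$ with the following property. For every $U>0$ there is $\Omega_0(U)$ such that, for $\Omega\ge\Omega_0$, problem (1.1) has a smooth steady solution $u_s$ with $u_s-Ue_1\in L^{3,\infty}$ and $\nabla u_s\in L^2$ for which the following hold.*

*(a) For $\kappa=0$ and every $v_{in}\in\mathbf H$, the solution of (1.2) satisfies*

$$
\sup_{t\ge0}\|v(t)\|_2+\Big(\int_0^\infty\|\nabla v\|_2^2\,dt\Big)^{1/2}\le\Omega^K\|v_{in}\|_2,\qquad \lim_{t\to\infty}\|v(t)\|_2=0.\tag{1.3}
$$

*In particular, the linearized generator has no spectrum in $\{\operatorname{Re}\lambda>0\}$ and no eigenvalue on the imaginary axis.*

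*(b) For $\kappa=1$, (1.3) holds whenever $v_{in}\in\mathbf H$ and $\|v_{in}\|_2\le\Omega^{-2K}$.*

**Remark 1.1.** Part (a) excludes the oscillatory instability that starts vortex shedding, for all $\Omega\ge\Omega_0$. By (b), no other time-periodic solution comes within $L^2$ distance $\Omega^{-2K}$ of $u_s$.

**Remark 1.2.** The theorem is local and concerns two-dimensional perturbations only. We do not prove that $u_s$ attracts large data. The threshold $\Omega_0(U)$ is not explicit, since one step uses compactness.

We now describe the proof. The strain of $u_s$ has size $\Omega/r^2$, so the kinetic energy gives no useful control. We work instead with the vorticity in the resolvent problem. The streamlines are closed up to radius $r\sim\Omega/U$, and we call this region the eddy. An instability would need a feedback loop between the wall and the wake. Up to small powers of $\Omega$, this loop has three steps.

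1. Vorticity near the wall crosses the eddy, and its gradient is reduced by a factor $\Omega^{-2}$.
2. The vorticity that escapes induces a velocity at the wall, at a cost $\Omega^{5/3}$.
3. This velocity creates a new boundary layer, at a cost $\Omega^{1/4}$.

The product is $\Omega^{-1/12}$, so the loop contracts.

Several tools come from earlier work. As in [1], we damp the non-zero modes by the shear and treat the zero mode by a separate energy estimate. The compactness argument in the eddy follows the idea of [3] that mixing enhances dissipation except on $H^1$ eigenfunctions of the transport. The no-slip condition is handled with Airy correctors, as in [2, 20]. The passage to the nonlinear problem uses smoothing estimates in the sense of Kato [11] and the space $L^{3,\infty}$, which was used for the whole plane in [22].

### 1.1 Notations

**Miscellaneous.** We write $a^\perp=(-a_2,a_1)$ and $\operatorname{curl}a=\partial_1a_2-\partial_2a_1$. We set $D_s=\{1<r<s\}$ and $A_s=\{s<r<2s\}$, and $[h]_s$ is the mean of $h$ over $A_s$. The letters $c,C,K_i$ denote absolute constants. The constant in $X\lesssim Y$ may depend on $U$ and on the parameters $J,\eta,M$ introduced below, but not on $\Omega$, $\lambda$ or the solution. Throughout, $\Omega$ is large in terms of $U,J,\eta,M$.

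**Fourier analysis.** We expand $h=\sum_nh_n(r)e^{in\theta}$ and put $h_{\neq}=h-h_0$. A hat denotes the Fourier transform on $\mathbb R^2$. Functions on $D$ are extended by zero when necessary. The Oseen operator is $\mathcal O_\lambda=\lambda+U\partial_1-\Delta$, and $\mathcal K$ is the Biot–Savart kernel.

**Functional spaces.** We write $\|\cdot\|_p$ for the $L^p$ norm and $\|\cdot\|_{p,q}$ for the Lorentz norm. The space $\mathbf H^1_0$ consists of the divergence-free fields in $H_0^1(D)$. For functions of space and time,

$$
|||h|||_T=\|h\|_{L^2((0,T)\times D)},\qquad \|v\|_{\mathcal X_T}=\sup_{t\le T}\|v(t)\|_2+|||\nabla v|||_T .
$$

## 2 The resolvent estimate

### 2.1 Outline of the proof

We linearize around an approximate steady flow, which is constructed in §A.1.

**Lemma 2.1.** *Let $J\ge1$. There is $\Psi=\Omega\log r+\tilde\Psi\in C^\infty(\overline D)$ such that $V=\nabla^\perp\Psi$, $\tilde V=\nabla^\perp\tilde\Psi$, $V_\star=V-Ue_1$ and $\omega_V=\operatorname{curl}V$ have the following properties.*

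1. *$V=\Omega e_\theta$ on $r=1$, $|\tilde V|\lesssim1$ and $|V_\star|+r|\nabla V|\lesssim\Omega/r$. For $r\ge2$ and $j=0,1,2$ we have $|\nabla^j\tilde\Psi|\lesssim r^{1-j}$.*
2. *$\omega_V=0$ for $r\ge2$, and $|\omega_V|\lesssim(r-1)^{-1}$.*
3. *$V\cdot\nabla V-\Delta V+\nabla P=g_V$, where $g_V=0$ for $r\ge2$ and $|g_V|\lesssim\Omega^{-J}$.*

Put $\mathcal Lv=-\Delta v+V\cdot\nabla v+v\cdot\nabla V$ and $w=\operatorname{curl}v$. Up to a gradient,

$$
\lambda v+\mathcal Lv=\mathcal O_\lambda v+Qv,\qquad Qv=wV_\star^\perp+\omega_Vv^\perp .\tag{2.1}
$$

For $v\in\mathbf H_0^1$ we have $\|\nabla v\|_2=\|w\|_2$, and Hardy's inequality gives

$$
\|\omega_Vv\|_2\lesssim\|\partial_rv\|_{L^2(D_2)},\qquad \|rQv\|_2\lesssim\Omega\|\nabla v\|_2 .\tag{2.2}
$$

The main step of the paper is the following.

**Proposition 1.** *There is an absolute constant $K_1$ such that, if $\operatorname{Re}\lambda\ge0$ and $v\in H^2\cap\mathbf H^1_0$ solves*

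$$
\lambda v+\mathcal Lv+\nabla p=f\quad\text{in }D,\tag{2.3}
$$

*then $\|\nabla v\|_2\le\Omega^{K_1}\|rf\|_2$.*

Write $\mathcal F=\|rf\|_2$. Testing (2.3) with $\bar v$ and using (2.2) gives

$$
|\lambda|\|v\|_2^2+\|\nabla v\|_2^2\lesssim(\mathcal F+\Omega\|\nabla v\|_2)\|v\|_2 .
$$

This settles the case $|\lambda|\ge\Omega^3$, so from now on $|\lambda|\le\Omega^3$. The vorticity $w\in H^1(D)$ solves

$$
(\lambda+V\cdot\nabla-\Delta)w=\operatorname{curl}(f-\omega_Vv^\perp).\tag{2.4}
$$

Fix $0<\eta\le1/26$ and $M\ge1$, to be chosen below, and set

$$
s_0=\Omega^\eta,\quad s_1=\Omega^{1-\eta},\quad N=\|w\|_{L^2(D_{s_0})},\quad E(s)=\|\nabla w\|_{L^2(r>s)},\quad \mathcal R=\mathcal F+\Omega^{-M}\|w\|_2 .
$$

We write

$$
X\preceq Y\quad\text{if}\quad X\le\Omega^{C\eta}Y+\Omega^C\mathcal R .
$$

The constant $C$ here is absolute. In particular, it does not depend on $\eta$ or $M$.

Our cut-off functions are constant on streamlines. Let $\rho=e^{\Psi/\Omega}$. By Lemma 2.1, in the region $2\le r\le2s_1$ we have

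$$
\rho/r=1+O(\Omega^{-\eta}),\qquad \nabla\rho=e_r+O(\Omega^{-\eta}),\qquad |\nabla^2\rho|\lesssim1/r .
$$

Fix a smooth $\chi:\mathbb R\to[0,1]$ which equals $0$ on $(-\infty,5/4]$ and $1$ on $[7/4,\infty)$. For $2\le s\le s_1$, let $\chi_s=\chi(\rho/s)$ in $A_s$, extended by $0$ inside and by $1$ outside. Then $V\cdot\nabla\chi_s=0$. Testing (2.3) with $\nabla^\perp\phi$ and using the no-slip condition gives the flux identity

$$
\lambda\int_D(1-\phi)w=\int_{A_s}\big(\nabla w\cdot\nabla\phi+f\cdot\nabla^\perp\phi\big),\qquad\phi\in\{\chi_s,\chi_s^2\}.\tag{2.5}
$$

Let $\chi_*=\chi_{s_1}$ and $\mu=\int_D(1-\chi_*)w$. Let $\varphi$ be the multiple of $\chi_*(1-\chi_*)$ with integral one. We split the solution into a near part $\zeta$ and a far part:

$$
\zeta=(1-\chi_*)w-\mu\varphi,\qquad w^{\rm f}=\chi_*w+\mu\varphi,\qquad v^{\rm f}=v-\mathcal K*\zeta .
$$

Since $\zeta$ has compact support and integral zero, $v^{\rm f}\in H^1(\mathbb R^2)$ and $\operatorname{curl}v^{\rm f}=w^{\rm f}$. The field $v^{\rm f}$ is harmonic in $\{r<s_1\}$. The size of the solution at the edge of the eddy is measured by

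$$
\mathcal E=E(s_1)+s_1^{-1}\|w\|_{L^2(A_{s_1})}+s_1^{-2}|\mu|+\mathcal F .
$$

**Proposition 2.** *The following estimates hold.*

*(1) Decay across the eddy:*
$$
\|rw\|_{L^2(D_{2s_1})}+\|w\|_{L^1(D_{2s_1})}\preceq N,\qquad\mathcal E\preceq\Omega^{-2}N,\qquad \mathcal E\preceq0\ \text{ if }|\lambda|\ge1.\tag{2.6a}
$$

*(2) Far field estimate:*
$$
\|w\|_2\preceq N,\qquad(\Omega+|\lambda|)^{1/4}\|v^{\rm f}\|_\infty\preceq\Omega^{-1/12}N.\tag{2.6b}
$$

*(3) Enhanced dissipation estimate:*
$$
\|\zeta_{\neq}\|_2\preceq\Omega^{-1/13}N.\tag{2.6c}
$$

*(4) Zero mode estimate:*
$$
\|w_0\|_{L^2(D_{s_0})}\preceq\Omega^{-1/26}N.\tag{2.6d}
$$

These estimates imply Proposition 1. Indeed, $\zeta=w$ in $D_{s_1}$, so (2.6c) and (2.6d) give $N\preceq\Omega^{-1/26}N$. Fixing $\eta$ small, we obtain $N\le\Omega^C\mathcal R$. Then (2.6b) gives $\|w\|_2\le\Omega^C(\mathcal F+\Omega^{-M}\|w\|_2)$, and we take $M=C+1$. We prove the four estimates in order.

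### 2.2 Decay across the eddy, (2.6a)

In the eddy, solutions satisfy a Poincaré inequality with an arbitrarily small constant.

**Lemma 2.2.** *For every $\epsilon>0$ there is $L=L(\epsilon,U,J,\eta)$ such that the following hold for $\Omega\ge L$ and $2\le s\le s_1$.*

*(i) If $|\lambda|s^2\ge L$, then $s^{-1}\|w\|_{L^2(A_s)}\le\epsilon E(s)+L\mathcal F$.*

*(ii) For every $\lambda$, $\ s^{-1}\|w-[w]_s\|_{L^2(A_s)}\le\epsilon E(s)+L\mathcal F+L|\lambda|s\|w\|_{L^2(D_{2s})}$.*

*Proof.* Suppose that (i) or (ii) fails along a sequence with $L\to\infty$. We suppress the index. Put $\alpha=0$ in case (i) and $\alpha=[w]_s$ in case (ii). For $y\in A_1$ let $W(y)=w(sy)-\alpha$, and normalize $\|W\|_{L^2(A_1)}=1$. Then $\|\nabla W\|_2\le1/\epsilon$ and $\mathcal F\to0$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $W_\infty\neq0$.

With $\Lambda=\lambda s^2$, equation (2.4) becomes

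$$
\Lambda(W+\alpha)+\Omega\,V^s\cdot\nabla W=\Delta W+\operatorname{curl}f^s .\tag{2.7}
$$

Here $f^s=sf(s\,\cdot)\to0$ in $L^2$, and $V^s=sV(s\,\cdot)/\Omega\to y^\perp/|y|^2$ uniformly. For $\phi\in C_c^\infty(1,2)$, the test functions $\phi(\rho(sy)/s)$ annihilate the transport term and converge in $C^1$ to $\phi(|y|)$.

In case (i), $|\Lambda|\to\infty$. Dividing (2.7) by $|\Lambda|+\Omega$ and passing to a further subsequence, we find

$$
aW_\infty+a'|y|^{-2}\partial_\theta W_\infty=0,\qquad |a|+a'=1 .
$$

If $a\neq0$, every angular mode of $W_\infty$ vanishes almost everywhere, which is impossible. If $a=0$, then $W_\infty$ is radial. Testing (2.7) with the functions above and dividing by $\Lambda$ gives $\int W_\infty\phi(|y|)\,dy=0$ for all $\phi$. Again $W_\infty=0$.

In case (ii), $|\lambda|s\|w\|_{L^2(D_{2s})}\to0$. Hence the first term of (2.7) tends to zero in $L^2$, and the left side of (2.5) tends to zero. Dividing (2.7) by $\Omega$ shows that $W_\infty$ is radial. The test functions above then show that it is harmonic, so $W_\infty=a\log|y|+a'$. Passing to the limit in (2.5) gives $a=0$. Since $W_\infty$ has mean zero, it vanishes, which is a contradiction. ∎

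Next we test (2.4) with $\chi_s^2\bar w$ and take real parts. The transport term drops out and the term in $\lambda$ is non-negative. In the terms containing $\nabla\chi_s^2$, we write $w=(w-\alpha)+\alpha$ and apply (2.5) to the constant part. For every $\alpha\in\mathbb C$ this gives

$$
E(2s)^2\le C\Big(s^{-2}\|w-\alpha\|_{L^2(A_s)}^2+\mathcal F^2+|\alpha\lambda|\,\|w\|_{L^1(D_{2s})}\Big).\tag{2.8}
$$

In particular, $E(4)\lesssim\|w\|_2+\mathcal F$.

By Poincaré's inequality, $|[w]_{2s}-[w]_s|\lesssim\|\nabla w\|_{L^2(s<r<4s)}$. We sum this over dyadic annuli until the radius exceeds $\Omega^M$, where the mean is $\lesssim\Omega^{-M}\|w\|_2$. By Cauchy–Schwarz,

$$
|[w]_s|+s^{-1}\|w\|_{L^2(A_s)}\lesssim(\log\Omega)^{1/2}E(s)+\mathcal R\qquad(s\ge2).\tag{2.9}
$$

Let $\vartheta_0=2^{-2M/\eta}$. Suppose that $E(2s)\le\vartheta_0E(s)+X$ for $s'\le s\le s''/2$, where $s'\ge4$ and $s''\ge2\Omega^{\eta/2}s'$. Iterating gives

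$$
E(s'')\le\Omega^{-M}E(4)+2X\lesssim\mathcal R+X .
$$

We use this twice, with $\epsilon$ in Lemma 2.2 a small multiple of $\vartheta_0$.

First, combine (2.8) for $\alpha=[w]_s$ with Lemma 2.2(ii), (2.9) and Young's inequality. This gives the recursion for $4\le s\le s_0/2$, with $X\lesssim(\log\Omega)^{1/2}|\lambda|s_0N+\mathcal R$. Therefore

$$
E(s_0)\preceq|\lambda|N .
$$

Second, combine (2.8) for $\alpha=0$ with Lemma 2.2(i). This gives the recursion with $X\lesssim\mathcal F$ as soon as $s\ge4$ and $|\lambda|s^2\ge L$. Therefore

$$
E(s)\lesssim\mathcal R\qquad\text{if }s_0\le s\le s_1\text{ and }|\lambda|s^2\ge\Omega^{2\eta}.\tag{2.10}
$$

If instead $s\ge s_0$ and $|\lambda|s^2\le\Omega^{2\eta}$, then $E(s)\le E(s_0)\preceq s^{-2}N$. Together with (2.9), we have shown that

$$
E(s)+s^{-1}\|w\|_{L^2(A_s)}\preceq s^{-2}N\qquad(s_0\le s\le s_1).
$$

Summing over $O(\log\Omega)$ annuli gives the first estimate in (2.6a). Hence $|\mu|\preceq N$, and the second estimate follows. By (2.5),

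$$
|\lambda\mu|\lesssim E(s_1)+\mathcal F.\tag{2.11}
$$

For $|\lambda|\ge1$, the third estimate follows from (2.9), (2.10) and (2.11).

### 2.3 Far field estimate, (2.6b)

Since $\chi_*$ and $\varphi$ are constant on streamlines,

$$
(\lambda+V\cdot\nabla-\Delta)w^{\rm f}=\operatorname{curl}(\chi_*f)+h,
$$

$$
h=-\nabla^\perp\chi_*\cdot f-2\nabla\chi_*\cdot\nabla w-w\Delta\chi_*+\mu(\lambda-\Delta)\varphi .
$$

The function $h$ is supported in $A_{s_1}$. By (2.5) it has integral zero, and by (2.11) it satisfies $\|h\|_2\lesssim\mathcal E/s_1$. Bogovskii's lemma [5, §III.3], rescaled to $A_{s_1}$, gives $e\in H^1_0(A_{s_1})$ with $\operatorname{curl}e=h$ and $\|e\|_2\lesssim\mathcal E$. Thus

$$
(\lambda+V\cdot\nabla-\Delta)w^{\rm f}=\operatorname{curl}(\chi_*f+e),\tag{2.12}
$$

or equivalently

$$
\mathcal O_\lambda v^{\rm f}+\nabla p^{\rm f}=g:=\chi_*f+e-w^{\rm f}V_\star^\perp\quad\text{in }\mathbb R^2 .
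$$

Directly from the definition of $w^{\rm f}$, we have $\|\nabla w^{\rm f}\|_2\lesssim\mathcal E$. For $0<a<1$, the fractional Hardy inequality and interpolation give $\|r^{a-1}w^{\rm f}\|_2\lesssim\|w^{\rm f}\|_2^a\|\nabla w^{\rm f}\|_2^{1-a}$. Hence

$$
\|(1+r)^ag\|_2\lesssim\Omega\mathcal E+\Omega\|w^{\rm f}\|_2^a\,\mathcal E^{1-a}.
$$

We apply the Oseen estimates (A.2). The first, with $a=\frac12+\eta$ and Young's inequality, bounds $\|w^{\rm f}\|_2$. The second, with $a=\frac13+\eta$, then bounds $\|v^{\rm f}\|_\infty$:

$$
\|w^{\rm f}\|_2\lesssim\Omega^{2+8\eta}\mathcal E,\qquad\|v^{\rm f}\|_\infty\lesssim\Omega^{5/3+8\eta}\mathcal E .
$$

By (2.6a), $\|w\|_2\le\|\zeta\|_2+\|w^{\rm f}\|_2\preceq N$. For $|\lambda|\le1$ we get $\|v^{\rm f}\|_\infty\preceq\Omega^{-1/3}N$. For $1\le|\lambda|\le\Omega^3$ we get $\|v^{\rm f}\|_\infty\preceq0$. This proves (2.6b).

### 2.4 Enhanced dissipation estimate, (2.6c)

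We need the following known result [2, §8]. It goes back to [20], and is stated in this form in [8, Lemmas A.1 and A.2]. The function $\mathcal A_0(z)=\int_{e^{i\pi/6}z}^\infty\operatorname{Ai}(t)\,dt$ has no zeros in $\{\operatorname{Im}z\le0\}$, and there

$$
\Big|\frac{\mathcal A_0'(z)}{\mathcal A_0(z)}\Big|\le C(1+|z|^{1/2}),\qquad\operatorname{Re}\frac{\mathcal A_0'(z)}{\mathcal A_0(z)}\le-c(1+|z|^{1/2}).\tag{2.13}
$$

**Lemma 2.3.** *Let $\operatorname{Re}\lambda\ge0$. Suppose that $\zeta\in H^1(D)$ vanishes for $r\ge\Omega$ and solves*

$$
(\lambda+\Omega r^{-2}\partial_\theta-\Delta)\zeta=\operatorname{curl}G\quad\text{in }D .
$$

*Put $a_n=\int_1^\infty\zeta_nr^{1-|n|}dr$. Then*

$$
\|\zeta_{\neq}\|_2\lesssim\Omega^{-1/13}\|rG\|_2+(\Omega+|\lambda|)^{1/4}\Big(\sum_{n\ne0}|n||a_n|^2\Big)^{1/2}.
$$

*Proof.* Fix $n\neq0$. We use the variable $t=\log r$, and $\|\cdot\|$ denotes the norm of $L^2(0,\infty;dt)$. With $g_1=r(G_\theta)_n$ and $g_2=r(G_r)_n$, the equation reads

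$$
-\zeta_n''+q\zeta_n=g_1'-ing_2,\qquad q(t)=n^2+in\Omega+\lambda e^{2t}.
$$

Put $\tau=\operatorname{Im}\lambda$ and

$$
m=|q(0)|^{1/2}+|\tau|^{1/3},\qquad
\nu=\begin{cases}(|n|\Omega)^{1/3},&|\lambda|\le2|n|\Omega,\\ |\lambda|^{1/2},&|\lambda|>2|n|\Omega.\end{cases}
$$

Then $m\ge|n|$, $m\gtrsim\Omega^{1/3}$, $\nu\ge\Omega^{1/3}$ and $m\lesssim|n|(\Omega+|\lambda|)^{1/2}$. Checking the two cases gives

$$
(m/|n|)^{1/2}\nu^{-1}\lesssim\Omega^{-1/12}.\tag{2.14}
$$

*Step 1: the Dirichlet problem.* Suppose that $-y''+qy=g_1'-ing_2$, $y(0)=0$ and $e^{2t}y,\,e^ty'\in L^2$. We claim that

$$
\|e^ty\|\lesssim\nu^{-1}\|e^tg\|.\tag{2.15}
$$

The functions $Y=e^ty$ and $\tilde g=e^tg$ satisfy

$$
-Y''+2Y'-Y+qY=\tilde g_1'-\tilde g_1-in\tilde g_2 .
$$

Testing with $\bar Y$ and taking real parts,

$$
\|Y'\|^2+n^2\|Y\|^2+\operatorname{Re}\lambda\,\|e^tY\|^2\lesssim\|\tilde g\|^2+\|Y\|^2 .\tag{2.16}
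$$

Now test with $\vartheta\bar Y$, where $\vartheta$ is real and Lipschitz with $|\vartheta|\le1$. Taking imaginary parts and using (2.16),

$$
\int\vartheta\operatorname{Im}q\,|Y|^2\lesssim\|\vartheta'\|_\infty\|Y\|\big(\|\tilde g\|+\|Y\|\big)+\|\tilde g\|^2+\|Y\|^2 .\tag{2.17}
$$

If $|\lambda|>2|n|\Omega$, take $\vartheta=\operatorname{sign}\tau$ and add (2.16). This gives $|\lambda|\|Y\|^2\lesssim\|\tilde g\|^2+\|Y\|^2$, and (2.15) follows.

Otherwise, consider $\operatorname{Im}q=n\Omega+\tau e^{2t}$. If it has no zero on $\mathbb R$, then $|\operatorname{Im}q|\ge|n|\Omega\ge\nu^2$, and we take $\vartheta=\operatorname{sign}n$. If it vanishes at $t_c\in\mathbb R$, then

$$
|\operatorname{Im}q|=|n|\Omega\,|1-e^{2(t-t_c)}|\gtrsim\nu^2\qquad\text{for }|t-t_c|\ge1/\nu .
$$

We then take $\vartheta=\operatorname{sign}(\operatorname{Im}q)\min(1,\nu|t-t_c|)$. Extending $Y$ by zero to $t<0$, we also have

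$$
\int_{|t-t_c|\le1/\nu}|Y|^2\lesssim\int_{|t-t_c|\ge1/\nu}|Y|^2+\nu^{-2}\|Y'\|^2 .
$$

In both situations, (2.16) and (2.17) give

$$
\nu^2\|Y\|^2\lesssim\nu\|Y\|(\|\tilde g\|+\|Y\|)+\|\tilde g\|^2+\|Y\|^2 .
$$

Since $\nu$ is large, (2.15) follows.

*Step 2: the boundary layer.* There is a solution $B=-\mathcal A'$ of $B''=(q(0)+2i\tau t)B$ such that

$$
\mathcal A(0)=1,\qquad B(0)\neq0,\qquad|\mathcal A(t)|\le e^{-cmt},\qquad|B(t)|\le Cme^{-cmt}.\tag{2.18}
$$

For $\tau=0$, take $\mathcal A=e^{-\sqrt{q(0)}\,t}$. For $\tau>0$, put $\ell=(2\tau)^{1/3}$ and $z=-iq(0)/\ell^2$, and take

$$
\mathcal A(t)=\mathcal A_0(z+\ell t)/\mathcal A_0(z).
$$

Here $\operatorname{Im}z\le0$, and $\ell(1+|z|^{1/2})$ is comparable to $m$. Thus (2.18) follows from (2.13) and the inequality $\int_0^S|z+s|^{1/2}ds\ge cS|z|^{1/2}$. The case $\tau<0$ follows by conjugation.

Since $\operatorname{Re}\lambda\le m^2$ and $|\lambda|\le2m^3$, we have

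$$
|(q-q(0)-2i\tau t)B|\lesssim(m^3t^2+m^2t)e^{2t}|B|\lesssim m^2e^{-cmt/2}.
$$

Hence $-B''+qB=g_3'$ for some $g_3$ with $\|e^tg_3\|\lesssim m^{1/2}$.

*Step 3: the moment condition.* Write $\zeta_n=y+\beta B$ with $y(0)=0$. By (2.15),

$$
\|e^ty\|\lesssim\nu^{-1}\big(\|e^tg\|+m^{1/2}|\beta|\big).\tag{2.19}
$$

Let $k=|n|-2$ and $T=\log\Omega$, so that $a_n=\int_0^T(y+\beta B)e^{-kt}dt$. Integrating by parts,

$$
\int_0^\infty Be^{-kt}dt=1-k\int_0^\infty\mathcal Ae^{-kt}dt .
$$

By (2.18), the modulus of the right side is at least $1-|k|/(k+cm)$. This is bounded below, because $-1\le k\le m$ and $m$ is large. The part of the integral over $t>T$ is $O(e^{-cmT/2})$. Therefore

$$
|\beta|\lesssim|a_n|+(T/|n|)^{1/2}\|e^ty\| .
$$

We insert (2.19) and use (2.14) to absorb the term in $\beta$. This gives $m^{1/2}|\beta|\lesssim m^{1/2}|a_n|+\Omega^{-1/13}\|e^tg\|$. Since $\|e^tB\|\lesssim m^{1/2}$, we conclude that

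$$
\|e^t\zeta_n\|\lesssim\Omega^{-1/13}\|e^tg\|+|n|^{1/2}(\Omega+|\lambda|)^{1/4}|a_n| .
$$

Squaring and summing over $n$ proves the lemma. ∎

Subtracting (2.12) from (2.4) shows that the near part $\zeta$ satisfies the hypothesis of Lemma 2.3, with

$$
G=(1-\chi_*)f-e-\omega_Vv^\perp-\zeta\tilde V^\perp .
$$

By (2.2), (2.6a) and (2.6b),

$$
\|rG\|_2\lesssim\mathcal F+s_1\mathcal E+\|w\|_2+\|r\zeta\|_2\preceq N .
$$

The moments $a_n$ are controlled by the no-slip condition. In the unit disk $v=0$, so $v^{\rm f}=-\mathcal K*\zeta$ there. Expanding $\log|x-y|$, we see that the stream function of $v^{\rm f}$ in the disk is

$$
\text{const}+\sum_{n\ne0}\frac{a_n}{2|n|}r^{|n|}e^{in\theta}.
$$

This function is harmonic for $r<s_1$, so the expansion remains valid at $r=2$. It follows that $|a_n|\lesssim2^{-|n|}\|v^{\rm f}\|_\infty$. Lemma 2.3 and (2.6b) now give (2.6c).

### 2.5 Zero mode estimate, (2.6d)

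Let $\mathsf v=(v_\theta)_0$, so that $w_0=\mathsf v'+\mathsf v/r$. The radial component $V_r=\tilde V_r$ has angular mean zero. Averaging the $\theta$ component of (2.3) therefore gives

$$
\lambda\mathsf v-\mathsf v''-\frac{\mathsf v'}r+\frac{\mathsf v}{r^2}=\mathsf f:=\big(f_\theta-\tilde V_rw_{\neq}-\omega_Vv_r\big)_0,\qquad\mathsf v(1)=0 .
$$

A radial vorticity induces no radial velocity, so $v_r=(\mathcal K*\zeta_{\neq}+v^{\rm f})_r$. Hardy's inequality and the harmonicity of $v^{\rm f}$ give

$$
\|\omega_Vv_r\|_2\lesssim\|\zeta_{\neq}\|_2+\|v^{\rm f}\|_\infty .
$$

Put $s_2=\Omega^{1/26}$. By (2.6b) and (2.6c), $\|\mathsf f\|_{L^2(D_{2s_2})}\preceq\Omega^{-1/13}N$. By Stokes' theorem and (2.6a), for $r\le2s_2$ we have $r|\mathsf v(r)|\le\|w\|_{L^1(D_{2s_2})}\preceq N$.

We test the equation with $\vartheta^2\bar{\mathsf v}$, where $\vartheta$ is a radial cut-off equal to $1$ for $r\le s_2$ and to $0$ for $r\ge2s_2$. This yields

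$$
\|(\vartheta\mathsf v)'\|_2+\|\vartheta\mathsf v/r\|_2\lesssim s_2\|\mathsf f\|_{L^2(D_{2s_2})}+s_2^{-1}\|\mathsf v\|_{L^2(A_{s_2})}\preceq\big(s_2\Omega^{-1/13}+s_2^{-1}\big)N .
$$

Since $s_0\le s_2$, we obtain (2.6d). Propositions 2 and 1 are proved.

## 3 Proof of Theorem 1

### 3.1 Basic setting

We first convert Proposition 1 into estimates which can absorb a wake. Below, $\mathfrak m$ denotes a bounded non-negative function in $L^{3,\infty}(D)$. Hölder's inequality gives $\|\mathfrak mv\|_2\lesssim\|\mathfrak m\|_{3,\infty}\|v\|_{6,2}$.

**Proposition 3.** *Let $K_2=K_1+3$. For $\operatorname{Re}\lambda>0$, $F\in L^2$ and $g\in L^{6/5,2}$, the equation $\lambda v+\mathcal Lv+\nabla p=\operatorname{div}F+g$ has a unique solution $v\in\mathbf H^1_0$, and*

$$
\|\nabla v\|_2+\|v\|_{6,2}\le\Omega^{K_2}\big(\|F\|_2+\|g\|_{6/5,2}\big).\tag{3.1}
$$

*Moreover, if $y$ is the finite energy solution of $\partial_ty+\mathcal Ly+\nabla p=\operatorname{div}F$ with zero initial and boundary data, then for all $T$,*

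$$
|||\mathfrak my|||_T\lesssim\Omega^{K_2}\|\mathfrak m\|_{3,\infty}|||F|||_T .\tag{3.2}
$$

*Proof.* The Leray projection $\mathbf L$ of $\mathcal L$ is a lower order perturbation of the Stokes operator. Hence $-\mathbf L$ generates an analytic semigroup on $\mathbf H$, with domain $H^2\cap\mathbf H_0^1$.

Suppose that $(\lambda+\mathbf L)v=f$ with $\operatorname{Re}\lambda>0$. Let $v^0\in\mathbf H_0^1$ solve $\mathcal O_\lambda v^0+\nabla p=f$. By (2.1), $v-v^0$ solves (2.3) with force $-Qv^0$. Proposition 1 and (2.2) give

$$
\|\nabla v\|_2\lesssim\Omega^{K_1+1}\|\nabla v^0\|_2 .\tag{3.3}
$$

The energy inequality for $\mathcal O_\lambda$ gives $\|\nabla v^0\|_2\le(\operatorname{Re}\lambda)^{-1/2}\|f\|_2$ and $\operatorname{Re}\lambda\,\|v\|_2\le\|f\|_2+\|Qv\|_2$. Thus the resolvent is bounded a priori, locally uniformly in $\{\operatorname{Re}\lambda>0\}$. By connectedness, this half-plane lies in the resolvent set of $-\mathbf L$. By analyticity, the semigroup grows more slowly than $e^{\gamma t}$ for every $\gamma>0$.

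For the force $\operatorname{div}F+g$, let $v^0$ be the Oseen solution from Lemma A.2(b), and add to it the solution of (2.3) with force $-Qv^0$. This gives the unique solution $v$, and (3.3) holds. Since $1/r\in L^3(D)$, (2.2) implies $\|Qv\|_{6/5}\lesssim\Omega\|\nabla v\|_2$. Applying Lemma A.2(b) to $v$, with $g$ replaced by $g-Qv$, proves (3.1).

For (3.2), set $F=0$ for $t>T$. Then $e^{-\gamma t}y\in L^2(0,\infty;H^1)$ for every $\gamma>0$. We apply (3.1) to the Laplace transform on $\operatorname{Re}\lambda=\gamma$, use Plancherel's theorem for $\mathfrak my$, and let $\gamma\to0$. ∎

### 3.2 The steady flow

Define

$$
\|b\|_Z=\|\nabla b\|_2+\|b\|_{6,2}+\|b\|_{3,\infty},\qquad\|F\|_Y=\|F\|_2+\|F\|_{3/2,\infty}.
$$

By Hölder's inequality, $\|b\otimes b'\|_Y\lesssim\|b\|_Z\|b'\|_Z$.

**Lemma 3.1.** *Let $\|F\|_Y<\infty$, and let $g\in L^2$ vanish for $r\ge2$. Then $\mathcal Lb+\nabla p=\operatorname{div}F+g$ has a divergence-free weak solution which vanishes on $r=1$ and satisfies*

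$$
\|b\|_Z\le\Omega^{K_2+2}(\|F\|_Y+\|g\|_2).
$$

*Proof.* Let $b$ be a weak limit of the solutions in Proposition 3 as $\lambda\downarrow0$. It solves the equation and satisfies (3.1). We rewrite the equation as

$$
\mathcal O_0b+\nabla p=\operatorname{div}\tilde F+g,\qquad\tilde F=F-V_\star\otimes b-b\otimes V_\star .
$$

Since $1/r\in L^{2,\infty}\cap L^{3,\infty}$ on $D$, we have $\|\tilde F\|_Y\lesssim\|F\|_Y+\Omega\|b\|_{6,2}$. By Lemma A.2(a), the same equation holds in $\mathbb R^2$ after adding compactly supported terms $T_1$ and $T_0$ to $\tilde F$ and $g$.

Let $\Gamma$ be the Oseen tensor. Then

$$
b=\nabla\Gamma*(\tilde F+T_1)+\Gamma*(g+T_0).
$$

Indeed, by (A.3) and the weak Young inequality, the right side belongs to $L^{3,\infty}$, with norm $\lesssim\|\tilde F+T_1\|_{3/2,\infty}+\|g+T_0\|_1$. The difference of the two sides solves the homogeneous Oseen system in $\mathbb R^2$. It is therefore a polynomial, and it vanishes because it lies in $L^6+L^{3,\infty}$. The stated bound follows. ∎

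Now fix $J=2K_2+6$. The field $u_s=V+b$ is a steady solution if

$$
\mathcal Lb+\nabla p=-g_V-\operatorname{div}(b\otimes b).
$$

Let $b_0=0$, and let $b_1$ be given by Lemma 3.1 with force $-g_V$. Thus $\|b_1\|_Z\lesssim\Omega^{-K_2-4}$. For $j\ge1$, let $b_{j+1}-b_j$ be given by Lemma 3.1 with $g=0$ and $F=b_{j-1}\otimes b_{j-1}-b_j\otimes b_j$. By induction, $\|b_j\|_Z\le2\|b_1\|_Z$ and

$$
\|b_{j+1}-b_j\|_Z\lesssim\Omega^{-2}\|b_j-b_{j-1}\|_Z .
$$

The sequence therefore converges to a solution $b$ with

$$
\|b\|_Z\lesssim\Omega^{-K_2-4}.\tag{3.4}
$$

By the standard regularity theory [5], $u_s$ is smooth up to the boundary. The $H^1$ norm of $b$ on unit balls tends to zero at infinity, so interior estimates show that $b\to0$ uniformly. Hence $u_s$ solves (1.1) and has the integrability stated in Theorem 1. Note that $u_\star=u_s-Ue_1$ is bounded and $\|u_\star\|_{3,\infty}\lesssim\Omega$.

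### 3.3 Bootstrap argument

Since $u_s$ is bounded, the usual two-dimensional theory gives a unique global solution $v\in C([0,\infty);\mathbf H)\cap L^2_{loc}([0,\infty);\mathbf H_0^1)$ of (1.2). Ladyzhenskaya's inequality gives $|||v\otimes v|||_T\lesssim\|v\|^2_{\mathcal X_T}$.

Let $S(t)$ be the no-slip Oseen semigroup of Lemma A.2(c). Write $v=y^0+y$ with $y^0=S(t)v_{in}$. Then $y$ solves the problem in (3.2), with

$$
-F=V_\star\otimes y^0+y^0\otimes V_\star+b\otimes v+v\otimes b+\kappa\,v\otimes v .
$$

By Lemma A.2(c) and (3.2),

$$
|||\mathfrak mv|||_T\lesssim\|\mathfrak m\|_{3,\infty}\big(\|v_{in}\|_2+\Omega^{K_2}|||F|||_T\big).\tag{3.5}
$$

We use (3.5) with $\mathfrak m=|b|$, and Lemma A.2(c) with $\mathfrak m=|V_\star|$. By (3.4),

$$
|||F|||_T\lesssim\Omega\|v_{in}\|_2+\Omega^{-4}|||F|||_T+\kappa\|v\|^2_{\mathcal X_T}.
$$

The norm $|||F|||_T$ is finite, so the middle term can be absorbed.

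Next we regard $v$ as a solution of the Oseen equation with force $\operatorname{div}F'$, where

$$
-F'=u_\star\otimes v+v\otimes u_\star+\kappa\,v\otimes v .
$$

By (3.5) with $\mathfrak m=|u_\star|$,

$$
|||F'|||_T\lesssim\Omega^{K_2+2}\big(\|v_{in}\|_2+\kappa\|v\|_{\mathcal X_T}^2\big).\tag{3.6}
$$

Set $K=K_2+4$. The energy inequality for the Oseen equation now gives

$$
\|v\|_{\mathcal X_T}\le\Omega^{K-1}\big(\|v_{in}\|_2+\kappa\|v\|_{\mathcal X_T}^2\big).
$$

For $\kappa=0$, this proves the bound in (1.3). For $\kappa=1$ and $\|v_{in}\|_2\le\Omega^{-2K}$, the hypothesis $\|v\|_{\mathcal X_T}\le4\Omega^{K-1}\|v_{in}\|_2$ implies the same inequality with $4$ replaced by $2$. By continuity in $T$, it holds for all $T$.

In both cases, (3.6) shows that $F'\in L^2((0,\infty)\times D)$. For $t\ge t_0$, the energy inequality gives

$$
\|v(t)-S(t-t_0)v(t_0)\|_2\le\|F'\|_{L^2((t_0,\infty)\times D)} .
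$$

We let $t\to\infty$, using Lemma A.2(c), and then let $t_0\to\infty$. This shows that $\|v(t)\|_2\to0$.

Finally, a bounded semigroup has no generator spectrum in the open right half-plane, and an eigenvalue on the imaginary axis would contradict the decay. Theorem 1 is proved. ∎

## A Appendix

### A.1 The approximate flow

*Proof of Lemma 2.1.* We carry the boundary layer expansion of [7, 17] to arbitrary order. Let $\delta=\Omega^{-1/2}$ and $Y=(r-1)/\delta$, and consider the formal series

$$
\Psi=\Omega\log r+\sum_{j\ge0}\delta^jH_j(r,\theta)+\sum_{j\ge1}\delta^j\Phi_j(Y,\theta).
$$

Here $H_0=-U(r-r^{-1})\sin\theta+\gamma_0\log r$. For $j\ge1$, $H_j$ is $\gamma_j\log r$ plus a finite combination of the functions $r^{-|n|}e^{in\theta}$. Each $\Phi_j$ belongs to the algebra $\mathscr E$ spanned by the functions $Y^ke^{-zY}e^{in\theta}$ with $\operatorname{Re}z\ge2^{-1/2}$.

The boundary conditions $\Psi=0$ and $\partial_r\Psi=\Omega$ become

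$$
H_j+\Phi_j=0,\qquad\partial_rH_{j-1}+\partial_Y\Phi_j=0\qquad\text{on }r=1,\quad j\ge1.
$$

We expand the coefficients of the vorticity equation $\nabla^\perp\Psi\cdot\nabla\Delta\Psi=\Delta^2\Psi$ in powers of $r-1=\delta Y$. At order $\delta^{j-4}$ it reads

$$
(\partial_\theta-\partial_Y^2)\partial_Y^2\Phi_j=G_j ,
$$

where $G_j\in\mathscr E$ depends only on the $\Phi_i$ with $i<j$ and the $H_i$ with $i\le j-2$.

This equation is solvable in $\mathscr E$. For the zero mode the solution is unique. For $n\neq0$ we may add any multiple of $e^{-\sqrt{in}\,Y}e^{in\theta}$. We choose these multiples to satisfy the non-zero modes of the second boundary condition. Its zero mode then determines $\gamma_{j-1}$. The first boundary condition determines $H_j$ apart from $\gamma_j$. This completes the induction. All terms are real and independent of $\Omega$.

Take $k=2J+3$ and $\gamma_k=0$. Let $\vartheta(r)$ be a cut-off equal to $1$ near $r=1$ and to $0$ for $r\ge7/4$. Define

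$$
\tilde\Psi=\sum_{j=0}^k\delta^jH_j+\vartheta(r)\Big(\sum_{j=1}^k\delta^j\Phi_j-\delta^k(r-1)\,\partial_rH_k(1,\theta)\Big).
$$

The boundary conditions hold exactly, and properties 1 and 2 follow from this formula.

The residual $h=V\cdot\nabla\omega_V-\Delta\omega_V$ is $O(\delta^{k-3})=O(\Omega^{-J})$ and vanishes for $r\ge2$. Put

$$
g_V=-\frac{e_\theta}r\int_r^\infty h(s,\theta)\,s\,ds .
$$

The field $\omega_VV^\perp-\nabla^\perp\omega_V-g_V$ is curl-free and vanishes for $r\ge2$, so it is a gradient in $D$. This proves property 3. ∎

### A.2 Oseen estimates

We use the Hölder, Young and Hausdorff–Young inequalities in Lorentz spaces. All estimates below are uniform in $\lambda$.

**Lemma A.1.** *Let $\operatorname{Re}\lambda\ge0$. Suppose that $z\in H^1(\mathbb R^2)$ is divergence-free and solves $\mathcal O_\lambda z+\nabla p=\operatorname{div}F+g$ in $\mathbb R^2$. Then*

$$
\|z\|_{6,2}\lesssim\|F\|_2+\|g\|_{6/5,2}.\tag{A.1}
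$$

*If $F=0$, then*

$$
\|\nabla z\|_2\lesssim\|(1+r)^{1/2+\eta}g\|_2,\qquad\|z\|_\infty\lesssim\|(1+r)^{1/3+\eta}g\|_2 .\tag{A.2}
$$

*Moreover, the fundamental solution $\Gamma$ for $\lambda=0$ satisfies*

$$
\Gamma\in L^{3,\infty}(\mathbb R^2),\qquad\nabla\Gamma\in L^{3/2,\infty}(\mathbb R^2).\tag{A.3}
$$

*Proof.* Let $\sigma(\xi)=|\lambda+iU\xi_1+|\xi|^2|^{1/2}$, so that $|\hat z|\le\sigma^{-2}(|\xi||\hat F|+|\hat g|)$. We have $\sigma\ge|\xi|$ and $\sigma^2\ge|\operatorname{Im}\lambda+U\xi_1|$. Hence the set $\{\sigma<a\}$ has measure $\lesssim\min(a^2,a^3)$, and $\sigma^{-1}$ is bounded in $L^{2,\infty}\cap L^{3,\infty}$. This gives (A.1):

$$
\|z\|_{6,2}\lesssim\|\sigma\hat z\|_2\lesssim\|F\|_2+\|\sigma^{-1}\hat g\|_2\lesssim\|F\|_2+\|g\|_{6/5,2}.
$$

Now let $F=0$. For $\xi_2\neq0$, a residue computation gives

$$
\int\frac{|\xi|^2}{\sigma^4}\,d\xi_1\le\operatorname{Re}\int\frac{d\xi_1}{\lambda+iU\xi_1+|\xi|^2}=\operatorname{Re}\frac{\pi}{\sqrt{U^2/4+\lambda+\xi_2^2}}\le\frac{2\pi}U .
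$$

Therefore $\|\nabla z\|_2\lesssim\|g\|_{L^1_{x_1}L^2_{x_2}}$, and the first bound in (A.2) follows by Cauchy–Schwarz.

Next, $\sigma^{-2}$ is bounded in $L^p$ for $1<p<3/2$. Hence $\|z\|_\infty\lesssim\|\hat z\|_1\lesssim\|g\|_p$. Taking $p$ close to $3/2$ gives the second bound in (A.2).

Finally, $\Gamma(x)=\int_0^\infty k_t(x-Ute_1)\,dt$, where the kernel $k_t$ of the Stokes semigroup satisfies $|\nabla^jk_t(x)|\lesssim(t+|x|^2)^{-1-j/2}$. For $|x|\ge1$ we have

$$
t+|x-Ute_1|^2\gtrsim|x_1|+x_2^2+(x_1-Ut)^2 .
$$

Thus $|\nabla^j\Gamma|\lesssim(|x_1|+x_2^2)^{-(1+j)/2}$ for $|x|\ge1$ and $j=0,1$. Near the origin, $|\Gamma|\lesssim1+|\log r|$ and $|\nabla\Gamma|\lesssim1/r$. These bounds imply (A.3). ∎

**Lemma A.2.** *Let $F\in L^2(D)$ and $g\in L^{6/5,2}(D)$.*

*(a) Let $v$ be divergence-free, with $v|_{r=1}=0$ and $\nabla v\in L^2$, and suppose that*

$$
\mathcal O_\lambda v+\nabla p=\operatorname{div}F+g\quad\text{in }D.\tag{A.4}
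$$

*Then its zero extension solves the same equation in $\mathbb R^2$, with $F+T_1$ and $g+T_0$ in place of $F$ and $g$. The terms $T_0,T_1$ are supported in $\{r\le3\}$, and*

$$
\|T_0\|_2+\|T_1\|_2\lesssim(1+|\lambda|)\|\nabla v\|_2+\|F\|_2+\|g\|_{6/5,2}.
$$

*(b) For $\operatorname{Re}\lambda>0$, (A.4) has a unique solution $v\in\mathbf H^1_0$, and $\|\nabla v\|_2+\|v\|_{6,2}\lesssim\|F\|_2+\|g\|_{6/5,2}$.*

*(c) Let $S(t)$ be the contraction semigroup on $\mathbf H$ of the no-slip Oseen equation. For $a\in\mathbf H$ and bounded $0\le\mathfrak m\in L^{3,\infty}$,*

$$
|||\mathfrak mS(\cdot)a|||_\infty\lesssim\|\mathfrak m\|_{3,\infty}\|a\|_2,\qquad\lim_{t\to\infty}\|S(t)a\|_2=0 .
$$

*Proof.* (a) Let $\phi=\nabla^\perp\psi$ be a divergence-free test field on $\mathbb R^2$, where $\psi$ has mean zero on the disk $B_3=\{r<3\}$. Put $\Pi\phi=\nabla^\perp(\vartheta\psi)$, where $\vartheta\in C_c^\infty(B_3)$ equals $1$ for $r\le2$. Then $\phi-\Pi\phi$ is an admissible test field in $D$, and $\|\Pi\phi\|_{H^1}\lesssim\|\phi\|_{H^1(B_3)}$.

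The distribution $\mathcal O_\lambda v-\operatorname{div}F-g$ therefore takes the same value on $\phi$ and on $\Pi\phi$. By Poincaré's inequality for $v$ on $D_3$, this value is bounded by $\|\phi\|_{H^1(B_3)}$ times the stated right side. The Hahn–Banach theorem provides $T_0$ and $T_1$.

(b) Existence and uniqueness follow from the Lax–Milgram lemma. For $|\lambda|$ larger than a constant depending on $U$, testing with $\bar v$ bounds $\|v\|_{H^1}$ directly. For bounded $\lambda$, part (a) and (A.1) give

$$
\|v\|_{6,2}\lesssim\|\nabla v\|_2+\|F\|_2+\|g\|_{6/5,2}.
$$

We combine this with the energy inequality $\|\nabla v\|_2^2\lesssim\|F\|_2\|\nabla v\|_2+\|g\|_{6/5,2}\|v\|_{6,2}$.

(c) We may assume $\|\mathfrak m\|_{3,\infty}=1$. The adjoint of $S(t)$ is the Oseen semigroup with $-U$ in place of $U$, and (b) applies to it as well. Let $z$ solve the adjoint equation with force $\mathfrak mh$ and zero initial data. By (b) and Plancherel's theorem, $|||\mathfrak mz|||_T\lesssim|||h|||_T$. The energy inequality then gives

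$$
\|z(T)\|_2^2\le2|||h|||_T\,|||\mathfrak mz|||_T\lesssim|||h|||_T^2 .
$$

Since $\langle z(T),a\rangle=\int_0^T\langle h(t),\mathfrak mS(T-t)a\rangle\,dt$, the first claim follows by duality.

Let $\mathbf A$ be the generator of $S$. Its adjoint is injective by the energy identity, so $\mathbf A$ has dense range. It is thus enough to prove the decay for $a=\mathbf Aa'$. Put $y=S(t)a'$, so that $\partial_ty=S(t)a$. Testing the equation with $\partial_ty$ gives

$$
\int_0^\infty\|S(t)a\|_2^2\,dt\le\|\nabla a'\|_2^2+U^2\int_0^\infty\|\nabla y\|_2^2\,dt<\infty .
$$

Since $\|S(t)a\|_2$ is non-increasing, it tends to zero. ∎
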